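\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vphi}{\varphi}
\newcommand{\G}{\Gamma}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\lap}{\triangle}
\newcommand{\bs}{\backslash}

\begin{document}
\title[Equidistribution of closed horocycles]
{On the rate of equidistribution of closed horocycles on hyperbolic surfaces}
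\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every non-compact hyperbolic surface of finite area the closed horocycles of length $1/y$ equidistribute, up to the contribution of the residual spectrum, with an error of $o(y^{1/2}/\sqrt{\log(1/y)})$. This improves the error $o(y^{1/2})$ in Sarnak's theorem and needs no arithmetic assumption. The corresponding $O$-bound is uniform over compact families of surfaces, and we prove that as a uniform bound it is best possible. For test functions in $H^1$ the power of the logarithm is also best possible on each individual surface for which Weyl's law for cusp forms fails. The upper bound extends to closed horospheres in hyperbolic manifolds of any dimension.
\end{abstract}

\maketitle

\section*{Introduction}
Each cusp of a hyperbolic surface of finite area is surrounded by a family of closed horocycles, and these become equidistributed in the unit tangent bundle as their length $1/y$ grows. The speed at which this happens is governed by the poles of the Eisenstein series. For the modular surface, Zagier \cite{Zagier81} observed that an error term of $O(y^{3/4-\epsilon})$ is equivalent to the Riemann hypothesis. For a general surface, Sarnak \cite{Sarnak81} proved an asymptotic expansion with one term for each pole in $(\tfrac12,1]$ and an error of $o(y^{1/2})$. Later work treated pieces of closed horocycles \cite{FlaminioForni03,Strombergsson04} and horospheres in higher dimensions \cite{Sodergren12}.

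The error $o(y^{1/2})$ comes from the Riemann--Lebesgue lemma, which gives no rate. The usual way to obtain a rate is to shift a contour into a pole-free region to the left of the critical line. For congruence groups such a region is supplied by the theory of Dirichlet $L$-functions. For a general lattice no explicit region is known, and there are lattices with poles arbitrarily close to the critical line \cite{Selberg90,PhillipsSarnak92}, so that no exponent larger than $\tfrac12$ holds for all of them. This leaves the question of whether there is any rate that is valid for every lattice, and if so what the best one is. In this paper we show that there is such a rate, and we determine the best rate that holds locally uniformly in the lattice.

We first fix some notation. Let $G=\PSL_2(\bbR)$, with Iwasawa coordinates $g=n_xa_yk_\theta$, where $g.i=x+iy\in\bbH$ and $\theta\in\bbR/\pi\bbZ$, and with Haar measure $\frac{dx\,dy\,d\theta}{\pi y^2}$. Let $\G<G$ be a lattice with $\kappa\geq 1$ cusps and let $X=\G\bs\bbH$. For the $j$'th cusp choose $\sigma_j\in G$ sending $\infty$ to that cusp and conjugating $\{n_x:x\in\bbZ\}$ to its stabilizer. We say that the point $\G\sigma_jn_xa_yk_\theta$, with $y\geq 1$, has height $y$ in this cusp. For $Y\geq 1$ let $X(Y)\subset X$ be obtained by removing all points of height at least $Y$.

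The average of a function $f$ on $\G\bs G$ over the closed horocycle of length $1/y$ around the first cusp is
\[\nu_y(f)=\int_0^1 f(\sigma_1n_xa_y)dx.\]
Let $1=s_0>s_1>\dots>s_J>\tfrac12$ be the poles of the Eisenstein series to the right of the critical line, and let $f_{\res}$ be the projection of $f\in C_c^\infty(\G\bs G)$ to the residual spectrum, constants included. Then $\nu_y(f_\res)=\sum_{j}c_j(f)y^{1-s_j}$, where $c_0(f)$ is the mean value of $f$. This is the main term in Sarnak's theorem, and we denote the error by
\[R_\G(f,y)=\nu_y(f)-\sum_{j=0}^Jc_j(f)y^{1-s_j}.\]
Let $D=\tfrac34-\Omega$, where $\Omega$ is the Casimir operator, normalized to agree with $\lap=y^2(\partial_x^2+\partial_y^2)$ on functions on $\bbH$. We use the Sobolev norm $\calS(f)=\norm{Df}+\norm{\partial_\theta^2Df}$, with norms taken in $L^2(\G\bs G)$.

\begin{thm}\label{t:1}
Let $\G<G$ be any non-uniform lattice and let $f\in C_c^\infty(\G\bs G)$.
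\begin{enumerate}
\item As $y\to0$,
\[R_\G(f,y)=o\left(\frac{y^{1/2}}{\sqrt{\log(1/y)}}\right).\]
\item If $f$ is supported over $X(Y)$, then for all $y\leq (2Y)^{-2}$,
\begin{equation}\label{e:uniform}
|R_\G(f,y)|\leq C_\G\,\calS(f)\frac{y^{1/2}}{\sqrt{\log(1/y)}},
\end{equation}
where $C_\G$ is bounded as $\G$ varies in a compact subset of Teichm\"uller space.
\end{enumerate}
\end{thm}

Our second result shows that the function of $y$ in \eqref{e:uniform} cannot be replaced by one of smaller order, whatever smoothness is imposed on $f$. Given a smooth curve $\G_\tau$ in Teichm\"uller space, we view the surfaces $\G_\tau\bs\bbH$ as a smooth family of metrics on one surface $X$, chosen to agree above height $2$ in the cusps.

\begin{thm}\label{t:2}
There are a smooth curve $\G_\tau$ in the Teichm\"uller space of $\G_0(11)$, a choice of cusp, a function $f\in C_c^\infty(X)$, and sequences $\tau_n\to0$ and $y_n\to 0$ such that
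\[|R_{\G_{\tau_n}}(f,y_n)|\gg \frac{y_n^{1/2}}{\sqrt{\log(1/y_n)}}.\]
\end{thm}

For a fixed lattice the size of the error is tied to the existence of cusp forms. Let $N_\G(T)$ count the Maass cusp forms with eigenvalue at most $\tfrac14+T^2$. Recall that $\G$ is called essentially cuspidal if $N_\G(T)\sim\frac{\vol(X)}{4\pi}T^2$. Selberg showed that congruence groups have this property. Following Phillips and Sarnak \cite{PhillipsSarnak85}, one expects that generic lattices do not; see \cite{Wolpert94,Luo01} for proofs in certain families under assumptions on eigenvalue multiplicities. Write $\norm{f}_{H^1}^2=\norm{f}^2+\norm{\nabla f}^2$ and let
\[\calR_Y(y)=\sup\{|R_\G(f,y)|:f\in C_c^\infty(X(Y)),\ \norm{f}_{H^1}\leq 1\}.\]

\begin{thm}\label{t:3}
Let $\G<G$ be a non-uniform lattice.
\begin{enumerate}
\item For every $Y\geq 1$, as $y\to0$,
\[\calR_Y(y)\ll \frac{y^{1/2}\log\log(1/y)}{\sqrt{\log(1/y)}}.\]
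\item If $\G$ is not essentially cuspidal, then for at least one of its cusps and all large $Y$ we have $\int_0^1\calR_Y(y)^2\frac{dy}{y^2}=\infty$. In particular,
\[\calR_Y(y)=\Omega\left(\frac{y^{1/2}}{\sqrt{\log(1/y)}\,\log\log(1/y)}\right).\]
\end{enumerate}
\end{thm}

Finally, the upper bound is not special to surfaces. For a hyperbolic manifold with cusps, let $\nu_y$ be the average over the closed horosphere at height $y$ around one of the cusps, in upper half space coordinates.

\begin{thm}\label{t:4}
Let $X$ be a non-compact hyperbolic manifold of finite volume and dimension $d\geq 2$. For any $f\in C_c^\infty(X)$, as $y\to 0$,
\[\nu_y(f)=\nu_y(f_\res)+o\left(\frac{y^{\frac{d-1}{2}}}{\sqrt{\log(1/y)}}\right).\]
\end{thm}

The upper bounds use no pole-free region. We write the error as the inner product of $f$ with a wave packet of Eisenstein series. As in the scattering theory of Lax and Phillips \cite{LaxPhillips76}, the mass of this packet in a compact set is controlled by the mass that has yet to leave through the cusps. The latter is a tail of the Fourier transform of the scattering matrix, and it can be estimated using only the total variation of that matrix along the critical line.

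\begin{rem}
The following heuristic explains the rate. An isolated pole at a small distance $\eta$ from the critical line has a residue of size about $\sqrt\eta$, so it contributes about $\sqrt{\eta}\,y^{1/2+\eta}$ to the error. This is largest when $\eta$ is of order $1/\log(1/y)$.
\end{rem}

\begin{rem}
In Theorem \ref{t:2} the lattice varies with $y$, and in Theorem \ref{t:3} only one derivative of the test function is controlled. We do not know whether the power of the logarithm in Theorem \ref{t:1} is sharp for a single lattice and a single smooth function.
\end{rem}

\section{Eisenstein series}
\subsection{Spectral decomposition}
We recall some standard facts, for which we refer to \cite{Hejhal83,Iwaniec02,Sarnak81}. A function on $G$ has weight $2m$ if $f(gk_\theta)=e^{2im\theta}f(g)$. Let $E_i^m(g,s)$ be the Eisenstein series of weight $2m$ attached to the $i$'th cusp. Its constant term at the $j$'th cusp is
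\begin{equation}\label{e:const}
\int_0^1E_i^m(\sigma_jn_xa_y,s)dx=\delta_{ij}y^s+\phi^m_{ij}(s)y^{1-s},
\end{equation}
where
\begin{equation}\label{e:weight}
\phi_{ij}^m(s)=\phi_{ij}(s)\prod_{k=0}^{|m|-1}\frac{1-s+k}{s+k},
\end{equation}
and $\Phi(s)=(\phi_{ij}(s))$ is the scattering matrix. We denote its determinant by $\vphi(s)$.

When the weight is fixed we abbreviate $E_i^m(\cdot,\tfrac12+it)$ to $E_i[t]$ and $\phi^m_{ij}(\tfrac12+it)$ to $\phi_{ij}[t]$, and we use square brackets in the same way for other functions of $s$. These are real analytic in $t\in\bbR$. The matrix $(\phi_{ij}[t])$ is symmetric and unitary, and
\begin{equation}\label{e:FE}
\phi_{ij}[-t]=\overline{\phi_{ij}[t]},\qquad E_i[-t]=\sum_j\phi_{ij}[-t]E_j[t].
\end{equation}
Moreover, $DE_i[t]=(1+t^2)E_i[t]$.

The Eisenstein series span the orthogonal complement of the cuspidal and residual spectrum. For $c_1,\dots,c_\kappa\in L^2(0,\infty)$ we have
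\begin{equation}\label{e:Plancherel}
\Big\|\sum_j\int_0^\infty c_j(t)E_j[t]dt\Big\|^2=2\pi\sum_j\int_0^\infty|c_j(t)|^2dt.
\end{equation}
If $f\in C_c^\infty(\G\bs G)$ has weight $2m$, its component in this complement is $\frac{1}{4\pi}\sum_j\int_\bbR\ip{f}{E_j[t]}E_j[t]dt$, and the spectral expansion of $f$ converges locally uniformly.

It is convenient to put $y=e^{-u}$ and to normalize the error as
\[r(f,u)=e^{u/2}R_\G(f,e^{-u}),\qquad u\in\bbR.\]
Apply $\nu_y$ to the spectral expansion. The cuspidal part contributes nothing and the residual part gives the main term. By \eqref{e:FE} we have $\sum_j\ip{f}{E_j[t]}\phi_{j1}[t]=\ip{f}{E_1[-t]}$, so the two terms of \eqref{e:const} make equal contributions. Hence, for $f$ of weight $2m$,
\begin{equation}\label{e:error}
r(f,u)=\frac{1}{2\pi}\int_\bbR\ip{f}{E_1[t]}e^{-itu}dt.
\end{equation}
By Bessel's inequality and Cauchy--Schwarz, this integral converges absolutely and $r(f,u)\ll\norm{Df}$ for all $u$. In weight zero the same argument gives $r(f,u)\ll\norm{f}_{H^1}$.

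\subsection{The scattering matrix}
To remove the poles of $\Phi$ on the right of the critical line, let
\begin{equation}\label{e:Theta}
B(s)=\prod_{j=0}^J\frac{s-s_j}{s-1+s_j},\qquad \Theta(s)=B(s)\Phi(s).
\end{equation}
Note that $|B|=1$ on the critical line. For a matrix, $\norm{\cdot}$ denotes the operator norm. The next proposition is a consequence of Selberg's theory. Since we need it uniformly in $\G$, we give a proof in the appendix.

\begin{prop}\label{p:var}
The function $\Theta(s)$ is holomorphic in $\Re(s)\geq\tfrac12$ and satisfies $\norm{\Theta(s)}\leq1$ there. For $T\geq1$,
\begin{equation}\label{e:var}
\int_{-T}^T\norm{\Phi'(\tfrac12+it)}dt\ll T^2.
\end{equation}
Both $J$ and the implied constant are bounded on compact subsets of Teichm\"uller space.
\end{prop}

For Theorem \ref{t:2} we also need poles that approach the critical line. Phillips and Sarnak \cite{PhillipsSarnak85} showed that the deformation defined by a holomorphic cusp form of weight $4$ destroys a Maass cusp form of eigenvalue $\tfrac14+t_0^2$ if the associated Rankin--Selberg $L$-function does not vanish at $\tfrac12+it_0$. For $\G_0(p)$, with $p$ prime, Luo \cite{Luo01} proved this non-vanishing for a positive proportion of the cusp forms. By \cite{PhillipsSarnak92} (see also \cite[Section 2]{PetridisRisager13}), the embedded eigenvalues and the poles of $\vphi$, taken together, vary continuously under deformation, so a destroyed eigenvalue becomes a pole. We use these results in the following form.

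\begin{prop}[\cite{PhillipsSarnak85,PhillipsSarnak92,Luo01}]\label{p:PS}
There are a smooth curve $\G_\tau$ in Teichm\"uller space, passing through $\G_0(11)$ at $\tau=0$, a number $t_0>0$, and a sequence $\tau_n\to0$ such that the scattering determinant of $\G_{\tau_n}$ has a pole at $\tfrac12-\eta_n+i\gamma_n$, with $\eta_n>0$, $\eta_n\to0$ and $\gamma_n\to t_0$.
\end{prop}

\section{Proof of Theorem 1}\label{s:upper}
In this section the implied constants depend only on the constant in \eqref{e:var}. We normalize the Fourier transform by $\widehat\xi(v)=\int_\bbR\xi(t)e^{itv}dt$.

\subsection{Wave packets}
We begin with an elementary estimate. It is important that it is linear in the variation of $\xi$.

\begin{lem}\label{l:tail}
Let $\xi:\bbR\to\bbC^\kappa$ be smooth and compactly supported, with $|\xi|\leq1$. Then for all $V>0$,
\[\int_{|v|\geq V}|\widehat\xi(v)|^2dv\leq\frac{4\pi}{V}\int_\bbR|\xi'(t)|dt.\]
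\end{lem}
\begin{proof}
For $\delta>0$, Plancherel's theorem gives
\begin{equation}\label{e:diff}
\int_\bbR(2-2\cos\delta v)|\widehat\xi(v)|^2dv=2\pi\int_\bbR|\xi(t+\delta)-\xi(t)|^2dt.
\end{equation}
Since $|\xi(t+\delta)-\xi(t)|^2\leq2\int_t^{t+\delta}|\xi'|$, the right hand side is at most $4\pi\delta\int|\xi'|$. Now average over $0<\delta<2/V$. For $|v|\geq V$ the average of $2-2\cos\delta v$ is $2-\frac{V}{v}\sin(\frac{2v}{V})\geq1$.
\end{proof}

The regions of height greater than $1$ in the cusps are embedded and disjoint, by Shimizu's lemma. For $Y\geq1$ let $\Lambda^Y$ be the truncation operator, which subtracts from a function its constant term above height $Y$ in each cusp. If $F$ is square integrable of weight $2m$, with constant terms $F_j(y)$, then
\begin{equation}\label{e:trunc}
\norm{\Lambda^YF}^2=\norm{F}^2-\sum_j\int_Y^\infty|F_j(y)|^2\frac{dy}{y^2}.
\end{equation}

Fix a weight $2m$. For a real valued $h\in C_c^\infty(\bbR)$ and $u\in\bbR$, define
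\[W_h(u)=\int_\bbR h(t)e^{itu}E_1[t]dt,\qquad \xi_h(t)=h(t)\big(\phi_{11}[t],\dots,\phi_{1\kappa}[t]\big).\]
Thus $W_h(u)$ is a function on $\G\bs G$, and $DW_h(u)=W_{(1+t^2)h}(u)$. We say that $h$ is adapted to $T\geq1$ if it is supported in $[-T,T]$ and $|h^{(k)}|\leq T^{-k}$ for $k=0,1,2$.

\begin{prop}\label{p:packet}
Let $h$ be adapted to $T$, let $Y\geq 1$, and let $u\geq2\log(2Y)$. Then
\begin{equation}\label{e:identity}
\begin{split}
\norm{\Lambda^YW_h(u)}^2={}&\int_{u-\log Y}^\infty|\widehat\xi_h(v)|^2dv\\
&+2\pi\int_\bbR h(t)h(-t)\phi_{11}[t]e^{2itu}dt+O(u^{-3/2}),
\end{split}
\end{equation}
and
\begin{equation}\label{e:packet}
\norm{\Lambda^YW_h(u)}^2\ll\min\Big\{T,\frac{T^2+|m|}{u}\Big\}.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{e:FE} we have $W_h(u)=\sum_j\int_0^\infty c_j(t)E_j[t]dt$ with
\[c_j(t)=h(t)e^{itu}\delta_{1j}+h(-t)e^{-itu}\phi_{1j}[-t].\]
Hence, by \eqref{e:Plancherel} and unitarity,
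\begin{equation}\label{e:total}
\norm{W_h(u)}^2=2\pi\int_\bbR h(t)^2dt+2\pi\int_\bbR h(t)h(-t)\phi_{11}[t]e^{2itu}dt.
\end{equation}
This is $O(T)$, which gives the first bound in \eqref{e:packet}. Since $|\xi_h|=|h|$, the first term on the right equals $\int_\bbR|\widehat\xi_h|^2$.

By \eqref{e:const}, the vector of constant terms of $W_h(u)$ at height $y=e^v$ is
\[e^{v/2}\big(\widehat h(u+v)\mathbf{e}_1+\widehat\xi_h(u-v)\big),\]
where $\mathbf{e}_1=(1,0,\dots,0)$. Integrating by parts twice gives $\widehat h(v)\ll T^{-1}v^{-2}$, so $\int_{\log Y}^\infty|\widehat h(u+v)|^2dv\ll T^{-2}u^{-3}$. Also $\int|\widehat\xi_h|^2\ll T$. Using Cauchy--Schwarz for the cross term, we find that the sum subtracted in \eqref{e:trunc} is
\[\int_{\log Y}^\infty|\widehat h(u+v)\mathbf{e}_1+\widehat\xi_h(u-v)|^2dv=\int_{-\infty}^{u-\log Y}|\widehat\xi_h(v)|^2dv+O(u^{-3/2}).\]
Subtracting this from \eqref{e:total} gives \eqref{e:identity}.

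Each factor in the product in \eqref{e:weight} has modulus one and total variation $2\pi$ on the critical line. It follows from \eqref{e:var} that both $\xi_h(t)$ and $h(t)h(-t)\phi_{11}[t]$ have total variation $O(T^2+|m|)$. We bound the first term in \eqref{e:identity} by Lemma \ref{l:tail}, noting that $u-\log Y\geq u/2$, and the second by one integration by parts. This gives the second bound in \eqref{e:packet}.
\end{proof}

\subsection{Summing over frequencies}
Fix a smooth dyadic partition of unity $1=\sum_{k\geq0}\psi_k(t)$, with $\psi_0$ supported in $[-2,2]$ and $\psi_k(t)=\psi(2^{-k}t)$ supported in $2^{k-1}\leq|t|\leq2^{k+1}$ for $k\geq1$. Put $h_k(t)=4^k\psi_k(t)/(1+t^2)$. After division by an absolute constant, both $\psi_k$ and $h_k$ are adapted to $2^{k+1}$, and
\begin{equation}\label{e:psih}
W_{\psi_k}(u)=4^{-k}DW_{h_k}(u).
\end{equation}

Let $f$ be supported over $X(Y)$, and write $f=\sum_mf_m$ with $f_m$ of weight $2m$. Each $f_m$ is also supported over $X(Y)$. This series converges in every Sobolev norm, and so does its projection to the residual spectrum. Therefore $r(f,u)=\sum_mr(f_m,u)$, and \eqref{e:error} gives
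\begin{equation}\label{e:sum}
r(f,u)=\frac{1}{2\pi}\sum_{m\in\bbZ}\sum_{k\geq0}\ip{f_m}{W_{\psi_k}(u)},
\end{equation}
where each wave packet is taken in weight $2m$. The truncation $\Lambda^Y$ has no effect over $X(Y)$. So for $u\geq2\log(2Y)$, \eqref{e:psih} and \eqref{e:packet} give
\begin{equation}\label{e:term}
\begin{split}
\sqrt u\,|\ip{f_m}{W_{\psi_k}(u)}|&=4^{-k}\sqrt u\,|\ip{Df_m}{\Lambda^YW_{h_k}(u)}|\\
&\ll2^{-k}(1+|m|)^{1/2}\norm{Df_m}.
\end{split}
\end{equation}
By Cauchy--Schwarz, the sum of the right hand side over $k$ and $m$ is $O(\calS(f))$. This proves \eqref{e:uniform}, and the uniformity in $\G$ follows from Proposition \ref{p:var}.

Now fix $\G$ and $f$. For each $k$ and $m$, the inner product $\ip{f_m}{W_{\psi_k}(u)}$ is the Fourier transform at $-u$ of the smooth compactly supported function $\psi_k(t)\ip{f_m}{E_1[t]}$. So the left hand side of \eqref{e:term} tends to zero as $u\to\infty$. By dominated convergence in \eqref{e:sum} we get $\sqrt u\,r(f,u)\to0$, which is the first statement of the theorem.\qed

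\section{Proof of Theorem 2}
Let $\G_{\tau_n}$, $\eta_n$, $\gamma_n$ and $t_0$ be as in Proposition \ref{p:PS}. We work in weight zero, take $n$ large, and often omit it from the notation. The lattices $\G_{\tau_n}$ lie in a compact subset of Teichm\"uller space, so all the constants below are independent of $n$. Fix $h\in C_c^\infty((0,\infty))$ with $0\leq h\leq1$ and $h=1$ near $t_0$.

\subsection{The effect of a pole}
We first show that a pole close to the critical line forces Lemma \ref{l:tail} to be sharp. This is in the spirit of the theorem of Newman and Shapiro \cite{NewmanShapiro62} on the Taylor coefficients of inner functions. The identity \eqref{e:Garsia} below is the one underlying the Garsia norm; see \cite[Chapter VI]{Garnett81}.

\begin{lem}\label{l:lower}
There is $\epsilon>0$ such that, after passing to a subsequence and renumbering the cusps, the numbers $u_n=\epsilon/\eta_n$ satisfy
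\[\int_{u_n}^\infty|\widehat\xi_h(v)|^2dv\gg\frac{1}{u_n}.\]
\end{lem}
\begin{proof}
The relation $\vphi(s)\overline{\vphi(1-\bar s)}=1$ shows that $\vphi$ vanishes at $w=\tfrac12+\eta+i\gamma$. Thus $\Theta(w)$ is a singular matrix of norm at most one, and its Hilbert--Schmidt norm satisfies $\norm{\Theta(w)}_\HS^2\leq\kappa-1$. Since $\Theta$ is bounded and holomorphic,
\[\Theta(w)=\int_\bbR\Theta[t]P(t)dt,\qquad P(t)=\frac{\eta}{\pi(\eta^2+(t-\gamma)^2)}.\]
As $\Theta[t]$ is unitary, expanding the square gives
\begin{equation}\label{e:Garsia}
\iint\norm{\Theta[t]-\Theta[t']}_\HS^2P(t)P(t')dt\,dt'=2\kappa-2\norm{\Theta(w)}_\HS^2\geq2.
\end{equation}
The squared norm in the integrand is at most $4\kappa$. So there is $K$, depending only on $\kappa$, such that for $I=[\gamma-K\eta,\gamma+K\eta]$ the complement of $I\times I$ contributes at most $1$ to \eqref{e:Garsia}. Using $P\leq1/(\pi\eta)$ we get
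\[\iint_{I\times I}\norm{\Theta[t]-\Theta[t']}_\HS^2dt\,dt'\geq\pi^2\eta^2.\]
Hence there is $0<\delta\leq2K\eta$ with $\int_I\norm{\Theta[t+\delta]-\Theta[t]}_\HS^2dt\gg\eta$.

The support of $h$ is bounded away from zero and $J$ is bounded, so each derivative of $B[t]$ is bounded on this support, uniformly in $n$. In particular $B[t+\delta]-B[t]\ll\eta$ on $I$, and the last lower bound also holds with $\Phi$ in place of $\Theta$. It then holds for one of the rows of $\Phi$, which we may take to be the first. Since $h=1$ on $I\cup(I+\delta)$, \eqref{e:diff} gives
\begin{equation}\label{e:low1}
\int_\bbR\min\{4,\delta^2v^2\}|\widehat\xi_h(v)|^2dv\geq c\eta
\end{equation}
for some $c>0$.

By Lemma \ref{l:tail} and \eqref{e:var} we have $\int_{|v|\geq a}|\widehat\xi_h|^2\leq C/a$ for all $a>0$. Therefore
\[\int_{|v|\leq V}v^2|\widehat\xi_h(v)|^2dv\leq\int_0^V2a\int_{|v|\geq a}|\widehat\xi_h(v)|^2dv\,da\leq2CV.\]
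Take $V=\epsilon/\eta$ with $\epsilon=c/(16CK^2)$. The range $|v|\leq V$ contributes at most $c\eta/2$ to \eqref{e:low1}, so
\begin{equation}\label{e:low2}
\int_{|v|\geq V}|\widehat\xi_h(v)|^2dv\geq\frac{c\eta}{8}\gg\frac1V.
\end{equation}

It remains to discard the range $v\leq-V$. Write $\xi_h=h^*\Theta_1$, where $\Theta_1$ is the first row of $\Theta[t]$ and $h^*(t)=h(t)/B[t]$. The function $h^*$ has bounded $C^2$ norm. Split it as $h^*=h^++h^-$, with $\widehat{h^+}$ supported in $[-V,\infty)$ and $\widehat{h^-}$ supported in $(-\infty,-V]$. By the Paley--Wiener theorem, $e^{-itV}h^+(t)$ is the boundary value of a function in the Hardy space of $\Re(s)>\tfrac12$. The same is then true of the entries of $e^{-itV}h^+\Theta_1$, so the Fourier transform of $h^+\Theta_1$ vanishes on $(-\infty,-V)$. Consequently
\[\int_{-\infty}^{-V}|\widehat\xi_h|^2\leq2\pi\int_\bbR|h^-\Theta_1|^2=\int_{-\infty}^{-V}|\widehat{h^*}|^2\ll V^{-3},\]
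and the lemma follows from \eqref{e:low2}.
\end{proof}

\subsection{Construction of the test function}
We will use Caccioppoli's inequality. If $F$ is smooth and $\chi$ is a real cutoff function with $\chi$ and $\nabla\chi$ bounded, then integration by parts gives
\begin{equation}\label{e:Cacc}
\int\chi^2|\nabla F|^2\ll\int_{\mathrm{supp}\,\chi}|F|\,(|F|+|DF|),
\end{equation}
provided that $\chi$ has compact support or that $F$ and its derivatives decay rapidly in the cusps.

Let $u=u_n$ and $F=W_h(u)$. Since $h(t)h(-t)=0$, Lemma \ref{l:lower} and \eqref{e:identity} show that, for each fixed $Y$ and all large $n$,
\begin{equation}\label{e:Flower}
\norm{\Lambda^YF}^2\geq c'/u,
\end{equation}
with $c'>0$ independent of $Y$. On the other hand, applying \eqref{e:packet} to a multiple of $(1+t^2)^kh$ gives
\begin{equation}\label{e:Fupper}
\norm{\Lambda^YD^kF}^2\ll_k1/u,\qquad k=0,1,2,\dots
\end{equation}

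Next we check that the mass in \eqref{e:Flower} lies in a compact set. In each cusp let $F^*$ be $F$ minus its constant term, which decays rapidly. Apply Wirtinger's inequality in $x$, then \eqref{e:Cacc} with a cutoff that vanishes for $y\leq1$ and equals one for $y\geq2$, and then \eqref{e:Fupper} with $Y=1$. For $Y\geq2$ this gives
\[\int_Y^\infty\!\!\int_0^1|F^*|^2\frac{dx\,dy}{y^2}\leq\frac{1}{(2\pi Y)^2}\int_2^\infty\!\!\int_0^1|\partial_xF^*|^2dx\,dy\ll\frac{1}{Y^2u}.\]
We can thus fix $Y\geq2$ so large that $\int_{X(Y)}|F|^2\gg1/u$.

Choose $\chi\in C_c^\infty(X(2Y))$ with $\chi\geq0$ and $\chi=1$ on $X(Y)$, and put $f_n=\sqrt{u}\,\chi F$. Then
\[\ip{f_n}{W_h(u)}\gg u^{-1/2}.\]
By \eqref{e:Fupper}, with $3Y$ in place of $Y$, and by elliptic regularity, the sequence $f_n$ is bounded in every $C^k$ norm. From \eqref{e:error} and Fourier inversion,
\[\ip{f_n}{W_h(u)}=\int_\bbR\widehat h(v)\,r(f_n,u+v)dv.\]
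Since $r(f_n,\cdot)=O(1)$ and $\widehat h$ decays rapidly, the range $|v|>u/2$ contributes $O(1/u)$. So there is $u_n'\in[\tfrac12u_n,\tfrac32u_n]$ with $|r(f_n,u_n')|\gg(u_n')^{-1/2}$.

After passing to a further subsequence, $f_n$ converges in $C^\infty$ to some $f\in C_c^\infty(X(2Y))$. The uniform bound \eqref{e:uniform}, applied to $\G_{\tau_n}$ and $f-f_n$, gives $r(f-f_n,u_n')=o((u_n')^{-1/2})$. Hence $|r(f,u_n')|\gg(u_n')^{-1/2}$, which is the claim with $y_n=e^{-u_n'}$.\qed

\section{Proof of Theorem 3}
Here $\G$ is fixed and we work in weight zero. Let $r_Y(u)=e^{u/2}\calR_Y(e^{-u})$.

For the first part, let $u\geq2\log(4Y)$ and put $M_k=\min\{2^{k/2},2^ku^{-1/2}\}$. By \eqref{e:packet} and \eqref{e:psih}, the norms of $W_{h_k}(u)$ and $DW_{h_k}(u)$ in $L^2(X(2Y))$ are $O(M_k)$ and $O(4^kM_k)$ respectively. By \eqref{e:Cacc}, the norm of $\nabla W_{h_k}(u)$ in $L^2(X(Y))$ is then $O(2^kM_k)$. For $f\in C_c^\infty(X(Y))$ we get
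\begin{align*}
\ip{f}{W_{\psi_k}(u)}&=4^{-k}\Big(\ip{\nabla f}{\nabla W_{h_k}(u)}+\tfrac34\ip{f}{W_{h_k}(u)}\Big)\\
&\ll\norm{f}_{H^1}\min\{2^{-k/2},u^{-1/2}\}.
\end{align*}
Summing over $k$ gives $r_Y(u)\ll u^{-1/2}\log u$, as claimed.

For the second part, note that $\int_0^1\calR_Y(y)^2y^{-2}dy=\int_0^\infty r_Y(u)^2du$ and that this quantity increases with $Y$. So it is enough to assume that it is finite for every cusp and every $Y$, and to deduce that $\G$ is essentially cuspidal. The $\Omega$-result then follows because $1/(u\log^2u)$ is integrable at infinity.

Fix a cusp $i$ and $Y\geq8$. The function $r_Y$ is bounded on $\bbR$, by the remark following \eqref{e:error}. For $y>Y$ and $f\in C_c^\infty(X(Y))$ we have $\nu_y(f)=0$, so that $R_\G(f,y)=-\nu_y(f_\res)\ll y^{1-s_J}\norm{f}$. Thus $r_Y(u)$ decays exponentially as $u\to-\infty$, and $r_Y\in L^2(\bbR)$.

Let $f_1,f_2,\ldots\in C_c^\infty(X(Y))$ be an orthonormal basis for the closure of this space in $H^1$. Then $r_Y(u)^2=\sum_k|r(f_k,u)|^2$. Similarly, the norm $A(t)$ of the functional $f\mapsto\ip{f}{E_i[t]}$ on this closure satisfies $A(t)^2=\sum_k|\ip{f_k}{E_i[t]}|^2$. Applying Plancherel's theorem to \eqref{e:error} for each $f_k$, we obtain
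\begin{equation}\label{e:A}
\int_\bbR A(t)^2dt=2\pi\int_\bbR r_Y(u)^2du<\infty.
\end{equation}

We compare this with the local Weyl law, which follows from the small time asymptotics of the heat kernel. If $w_j$ is an orthonormal basis of cusp forms with eigenvalues $\lambda_j$, then for any nonzero $\chi\in C_c^\infty(X)$ with $\chi\geq0$,
\begin{equation}\label{e:Weyl}
\sum_{\lambda_j\leq\frac14+T^2}\int_X\chi|w_j|^2+\frac{1}{4\pi}\sum_{i=1}^\kappa\int_{-T}^T\int_X\chi|E_i[t]|^2dt\sim\frac{T^2}{4\pi}\int_X\chi.
\end{equation}
In particular, $\int_{-T}^T\norm{E_i[t]}^2_{L^2(X(Y))}dt\ll T^2$.

Now take $\chi\in C_c^\infty(X(Y/2))$ with $0\leq\chi\leq1$ and $\chi=1$ on $X(Y/4)$. Testing the functional on $\chi E_i[t]$ and using \eqref{e:Cacc}, we get
\[\int_X\chi|E_i[t]|^2\leq A(t)\norm{\chi E_i[t]}_{H^1}\ll(1+|t|)A(t)\norm{E_i[t]}_{L^2(X(Y))}.\]
By Cauchy--Schwarz, \eqref{e:A} and dominated convergence,
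\[\int_{-T}^T\int_X\chi|E_i[t]|^2dt\ll T\left(\int_{-T}^T(1+|t|)^2A(t)^2dt\right)^{1/2}=o(T^2).\]
This holds for every cusp, so \eqref{e:Weyl} implies that
\[\liminf_{T\to\infty}\frac{N_\G(T)}{T^2}\geq\frac{\vol(X(Y/4))}{4\pi}.\]
Selberg's form of Weyl's law \cite[Chapter 11]{Iwaniec02} gives $\limsup N_\G(T)/T^2\leq\vol(X)/4\pi$. Letting $Y\to\infty$, we conclude that $\G$ is essentially cuspidal.\qed

\section{Proof of Theorem 4}
Let $\rho=\tfrac{d-1}{2}$. Lifting $f$ to a finite cover commutes with the projection to the residual spectrum, so we may assume that the cusp cross sections are tori. We scale the coordinates in each cusp so that the cross section at height one has volume one, which changes $y$ only by a constant factor.

With this normalization the scattering matrix is symmetric and unitary on the line $\Re(s)=\rho$. If we write $E_i[t]=E_i(\cdot,\rho+it)$, $D=1-\rho^2-\lap$ and $r(f,u)=e^{\rho u}\nu_{e^{-u}}(f-f_\res)$, then \eqref{e:FE}, \eqref{e:Plancherel} and \eqref{e:error} hold as stated; see \cite[Section 4]{Sodergren12} for the spectral theory. The constant terms are now $y^\rho(\delta_{ij}y^{it}+\phi_{ij}[t]y^{-it})$, and the measure in \eqref{e:trunc} is $y^{-d}dy$. Since $y^{2\rho-d}dy=dy/y$, the proof of \eqref{e:identity} is unchanged, once $Y$ is so large that the regions above height $Y$ are embedded and disjoint.

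By Remark \ref{r:higher} below, \eqref{e:var} holds with $T^d$ in place of $T^2$. Hence $\norm{\Lambda^YW_h(u)}^2\ll T^d/u$ for $h$ adapted to $T$. We apply this to a constant multiple of $h=4^{dk}(1+t^2)^{-d}\psi_k$, with $Y$ so large that $f$ vanishes above height $Y$, and get
\[\sqrt u\,|\ip{f}{W_{\psi_k}(u)}|\ll4^{-dk}2^{dk/2}\norm{D^df}.\]
The right hand side is summable in $k$, and the left hand side tends to zero as $u\to\infty$ for each $k$. The theorem follows by dominated convergence, as in Section \ref{s:upper}.\qed

\appendix
\section{Variation of the scattering matrix}
In this appendix we prove Proposition \ref{p:var}. The positivity used below is that of the time delay in scattering theory (cf.\ \cite{LaxPhillips76}).

\begin{proof}[Proof of Proposition \ref{p:var}]
The only poles of $\Phi$ in $\Re(s)\geq\tfrac12$ are simple poles at the points $s_j$, so $\Theta$ is holomorphic there. The Maass--Selberg relations show that $\Phi(\sigma+it)$ is bounded for $\tfrac12\leq\sigma\leq2$ and $|t|\geq1$ (see, e.g., \cite[Section 4.2]{Kelmer15}). For $\Re(s)>1$ we have
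\[\phi_{ij}(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\sum_{c}\frac{a_{ij}(c)}{c^{2s}},\]
where $a_{ij}(c)\geq0$ and $c$ runs over the positive lower left entries of $\sigma_i^{-1}\G\sigma_j$. By Shimizu's lemma all of these satisfy $c\geq1$, so $\Phi$ is also bounded for $\Re(s)\geq2$. Thus $\Theta$ is bounded in the half plane and unitary on its boundary. By the Phragm\'en--Lindel\"of principle, $\norm{\Theta(s)}\leq1$.

On the critical line put $Q=-\Theta^*\Theta'$, where the derivative is with respect to $s$. Differentiating $\Theta^*\Theta=I$ along the line shows that $Q$ is Hermitian. For any vector $\mathbf{v}$, the function $\sigma\mapsto|\Theta(\sigma+it)\mathbf{v}|^2$ on $[\tfrac12,\infty)$ is maximal at $\sigma=\tfrac12$, and hence $Q\geq0$. It follows that
\[\norm{\Theta'}=\norm{Q}\leq\mathrm{tr}\,Q=-\frac{\vphi'}{\vphi}(\tfrac12+it)+\kappa b(t),\]
where
\[b(t)=-\frac{B'}{B}(\tfrac12+it)=\sum_{j=0}^J\frac{2s_j-1}{(s_j-\frac12)^2+t^2}.\]
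Since $\norm{\Phi'}\leq\norm{\Theta'}+b$, we get
\begin{equation}\label{e:pointwise}
\norm{\Phi'(\tfrac12+it)}\leq-\frac{\vphi'}{\vphi}(\tfrac12+it)+(\kappa+1)b(t).
\end{equation}
Here $\int_\bbR b=2\pi(J+1)$. Each $s_j(1-s_j)$ is an eigenvalue below $\tfrac14$, so $J$ is bounded in terms of the signature of $\G$, by the theorem of Otal and Rosas \cite{OtalRosas09} applied to a torsion free subgroup of finite index.

To bound the first term in \eqref{e:pointwise} on average, we use the Selberg trace formula \cite[Theorem 10.2]{Iwaniec02} with the test function $e^{-t^2/T^2}$, for $T\geq1$. The contribution of the discrete spectrum is positive. The identity, elliptic and parabolic terms, and the term involving $\mathrm{tr}\,\Phi(\tfrac12)$, are $O(T^2)$ with a constant depending only on the signature. The hyperbolic terms are bounded by a constant multiple of
\[T\sum_{\gamma}e^{-\ell_\gamma^2/4},\]
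where $\gamma$ runs over the hyperbolic conjugacy classes and $\ell_\gamma$ is the length of the corresponding closed geodesic. On a compact subset of Teichm\"uller space each $\ell_\gamma$ changes by at most a fixed factor, so the sum over $\gamma$ is uniformly bounded there. We conclude that
\[-\int_\bbR e^{-t^2/T^2}\frac{\vphi'}{\vphi}(\tfrac12+it)dt\leq CT^2,\]
with $C$ bounded on compact sets. Multiplying \eqref{e:pointwise} by $e^{-t^2/T^2}$ and integrating gives \eqref{e:var}.
\end{proof}

\begin{rem}\label{r:higher}
The same argument applies to a fixed hyperbolic manifold of dimension $d$ with toral cusps. By \cite[Section 4.2 and Appendix A]{Kelmer15}, the entries of $\Phi$ are bounded for $\rho\leq\sigma\leq d$ and $|t|\geq1$, and for $\Re(s)>d-1$ each is $\Gamma(s-\rho)/\Gamma(s)$ times an absolutely convergent Dirichlet series. Hence, for a large enough $Y_0$,
\[\Theta(s)=Y_0^{2\rho-2s}\,\Phi(s)\prod_j\frac{s-s_j}{s-2\rho+s_j}\]
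is bounded in $\Re(s)\geq\rho$, where the product is over the poles in $(\rho,2\rho]$. As above, this gives $\norm{\Phi'}\leq-\vphi'/\vphi+O(1)$ on the line $\Re(s)=\rho$. Weyl's law (see \cite[Section 3]{Kelmer15}) bounds the integral of $-\vphi'/\vphi$ over $|t|\leq T$ by $O(T^d)$, so $\int_{-T}^T\norm{\Phi'(\rho+it)}dt\ll T^d$.
\end{rem}

\end{document}
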